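\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Optimal Rate of Eigenvector Universality\\ for Generalized Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

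\begin{abstract}
We prove that finitely many projections of finitely many eigenvectors of a real symmetric generalized Wigner matrix are jointly Gaussian up to an error $N^{-1/2+\e}$ in Kolmogorov distance. The eigenvectors may lie anywhere in the spectrum, and the exponent $1/2$ is optimal. This rate was known only for entries with smooth densities. We need no regularity of the entries, so Bernoulli matrices are included. The main ingredients are: (1) a moment matching by signed measures, with arbitrarily small polynomial error, (2) a decomposition according to the size of the eigenvalue gaps, with a different Gaussian component for each gap size and each frequency, and (3) relaxation, smoothing and level repulsion estimates for very small Gaussian components.
\end{abstract}

\noindent{\it Keywords:} Universality, Berry--Esseen theorem, Eigenvector moment flow, Level repulsion.

\tableofcontents

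\section{Introduction}

Eigenvectors of large random matrices are a standard model for the stationary states of chaotic quantum systems. For the Gaussian orthogonal ensemble (GOE) the eigenbasis is Haar distributed, so the projection $\sqrt N\ip{q}{u_k}$ of an eigenvector on a fixed unit vector is asymptotically normal. Knowles and Yin \cite{KY} and Tao and Vu \cite{TV12} extended this to Wigner matrices under moment matching conditions.

Bourgade and Yau \cite{BY} removed these conditions by introducing the eigenvector moment flow. Their main theorem states that, for generalized Wigner matrices and one direction $q$, the joint moments of the variables $N\ip{q}{u_k}^2$ converge to the Gaussian ones. The error is $N^{-c}$ with an unspecified $c>0$ depending on the moment, and a range of indices between the edge and the bulk is excluded. Marcinek and Yau \cite{MY} later treated several directions in the bulk. The largest entries of eigenvectors were studied in \cite{BL22,BBS,Osm,BL26}.

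The strongest quantitative results known to us are due to Benigni and Lopatto \cite{BL26}. For general entries they prove joint normality of arbitrary projections of arbitrary eigenvectors, with an error $N^{-c}$ for smooth test functions. If the rescaled entries have densities $e^{-V}$, with all derivatives of $V$ polynomially bounded, they obtain the rate $N^{-1/2+\e}$ in Kolmogorov distance, show that the exponent is optimal, and also allow a growing number of projections. Smoothness enters through the reverse heat flow \cite{EPRSY}, which removes the Gaussian component. They ask whether such results could instead be transferred by a comparison argument under a moment matching condition, as Zhang \cite{Zha} did for bulk eigenvalue gaps when the entries take sufficiently many values.

In this paper we prove the optimal rate with no assumption on the law of the entries beyond finite moments.

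\begin{definition}\label{def}
A generalized Wigner matrix is a real symmetric $N\times N$ matrix $H$ whose entries $h_{ij}$, $i\le j$, are independent and centered, with variances $\sigma_{ij}^2$ satisfying $\sum_i\sigma_{ij}^2=1$ and $C^{-1}\le N\sigma_{ij}^2\le C$, and with $\E|\sqrt Nh_{ij}|^p\le C_p$ for every $p$.
\end{definition}

Let $\la_1\le\dots\le\la_N$ be the eigenvalues and $u_1,\dots,u_N$ any measurably chosen orthonormal eigenbasis. Given distinct indices $k_1,\dots,k_n$ and deterministic unit vectors $q_{ab}\in\R^N$ ($a\le d$, $b\le n$), set
$$
Z_{ab}=\varsigma_b\sqrt N\ip{q_{ab}}{u_{k_b}},\qquad \mathscr N_{ab}=\ip{q_{ab}}{g_b}.
$$
Here the $\varsigma_b$ are independent uniform signs, independent of $H$, and the $g_b$ are independent standard Gaussian vectors in $\R^N$.

\begin{theorem}\label{main}
Fix $n,d\ge1$ and $\e>0$. There is $N_0$, depending only on $n,d,\e$ and the constants in Definition \ref{def}, such that for $N\ge N_0$, all distinct $k_1,\dots,k_n\in\{1,\dots,N\}$, all unit vectors $q_{ab}$ and all intervals $I_{ab}$,
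$$
\big|\P(Z_{ab}\in I_{ab}\text{ for all }a,b)-\P(\mathscr N_{ab}\in I_{ab}\text{ for all }a,b)\big|\le N^{-1/2+\e}.
$$
\end{theorem}

The following consequence contains the symmetric case of \cite[Theorem 1.2]{BY}, for all indices and with the best exponent.

\begin{corollary}[Convergence of moments]\label{mom}
For any polynomial $P$ in $nd$ variables, any $\e>0$ and $N$ large enough,
$|\E P(Z)-\E P(\mathscr N)|\le N^{-1/2+\e}$, uniformly in the indices and the directions.
\end{corollary}

Section \ref{sec:opt} gives a short computation showing that the exponent $1/2$ cannot be improved in either statement, even for entries taking two values. The proof also yields level repulsion with the GOE exponent in an explicit range. Throughout, we write
$$
\hat k=\min(k,N+1-k),\qquad \rho_k=(\hat k/N)^{1/3},
$$
so that $1/(N\rho_k)$ is the order of the eigenvalue spacing at index $k$.

\begin{theorem}[Level repulsion]\label{lr}
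For any $\e>0$ and $N$ large enough, uniformly in $1\le k<N$ and $\vt\ge N^{-1/4}$,
$$\P\big(\la_{k+1}-\la_k\le \vt/(N\rho_k)\big)\le N^\e\vt^2.$$
\end{theorem}

We do not treat Hermitian matrices or a growing number of projections.

The main obstacle is the comparison step. A Bernoulli variable shares only three moments with a variable having a Gaussian component of variance $t$, and the fourth moments differ by order $t$. This error is too large in a direct Lindeberg replacement. We cancel it, and the errors in all moments up to any fixed order, by convolving with a \emph{signed} measure. If an observable $F$ varies on scale $\theta$ in each entry and $t\ll\theta^4$, we obtain
$$
\E F(H)=\int\E F(\widetilde H+A)\,\nu(\rd A)+O(N^{-D}).
$$
Here $\widetilde H$ has a Gaussian component of variance $t$, the matrices $A$ have boundedly many nonzero entries, and $\nu$ has bounded total variation. Thus any bound for $\widetilde H$ that is stable under such perturbations passes to $H$. This formula is related to the Edgeworth expansion and to the reverse heat flow. It plays a role similar to the iterated comparison of Erd\H os and Xu \cite{EX}, which was applied to eigenvectors in \cite{Osm}.

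Here is how the exponent $1/2$ appears in the bulk. Restrict to the event that the gap next to $\la_k$ has size $\vt/N$, which has probability about $\vt^2$, and consider the characteristic function of the projection at frequency $\om\gtrsim1$. Then $\theta\approx\vt/\om$, so we may take $t\approx(\vt/\om)^4$. For $\om\approx1$ the eigenvector relaxes with relative error $(Nt)^{-1/2}$, and the total error is $\vt^2(N\vt^4)^{-1/2}=N^{-1/2}$. For large $\om$ the Gaussian component makes the characteristic function negligible as long as $\om\sqrt{Nt}\gg1$, that is, for $\om\ll\sqrt N\vt^2$. Cutting off the higher frequencies costs $\vt^2/(\sqrt N\vt^2)=N^{-1/2}$ again.

Section 2 collects local laws and defines the Gaussian divisible ensemble. Section 3 treats low frequencies by a maximum principle for the eigenvector moment flow, and Section 4 treats high frequencies. Section 5 proves level repulsion in the presence of a Gaussian component. The comparison formula is proved in Section 6, and the main results in Section 7.

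\section{Local laws}

\subsection{Notation.}
From now on $\e\in(0,1/100)$ is fixed and $N$ is large. An event has \emph{overwhelming probability} if its probability is at least $1-N^{-D}$ for every fixed $D$. We write $X\prec Y$ if, for every fixed $\xi>0$, $|X|\le N^\xi Y$ with overwhelming probability, uniformly in all parameters. If $|X|\le N^C$ and $Y\ge N^{-C}$ is deterministic, this is equivalent to $\|X\|_{L^p}\prec Y$ for all $p$. In that case it is preserved by conditional expectation and by averaging over a parameter.

Let $\gamma_k=2\cos\phi_k$, $\phi_k\in(0,\pi)$, be the $(k-\frac12)/N$ quantile of the semicircle law. We use the elementary estimates
\begin{gather}
\sin\phi_k\asymp\rho_k,\qquad |\phi_{k+1}-\phi_k|\asymp\frac1{N\rho_k^2},\qquad \rho_j\le\rho_k(1+|j-k|)^{1/3},\label{q1}\\
|\gamma_j-\gamma_k|\le\frac{C|j-k|}{N\rho_k},\qquad \sum_{j:|j-k|\ge L}\frac1{(\gamma_j-\gamma_k)^2}\le\frac{C(N\rho_k)^2}{L}\quad(1\le L\le\hat k).\label{q2}
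\end{gather}
In particular, for a small constant $c_0$,
\begin{equation}\label{sep}
\rho_j\le c_0\rho_k\quad\Longrightarrow\quad|\phi_j-\phi_k|\ge c\rho_k.
\end{equation}
The Stieltjes transform $m(z)$ of the semicircle law solves $m+1/m=-z$, $|m|<1$, and satisfies $\im m(\gamma_k+\ii\eta)\asymp\rho_k+\sqrt\eta$ for $0<\eta\le1$. For the matrix under consideration, $G(z)$ is the resolvent, $m_N=N^{-1}\Tr G$, and
$$\Psi=\sqrt{\frac{\im m}{N\eta}}+\frac1{N\eta},\qquad \eta=\im z.$$

\subsection{Sparse perturbations.}
Fix an integer $M$. We call a symmetric matrix $A$ \emph{sparse} if it has at most $M$ nonzero entries and $\|A\|\le N^{-\e/2}$.

\begin{lemma}\label{ll}
Let $H$ be a generalized Wigner matrix, $x,y$ deterministic unit vectors and $\xi>0$. The following bounds hold for $H+A$, simultaneously for all sparse $A$, all $k$, and all $z$ with $|\operatorname{Re}z|\le3$ and $N^{-1+\xi}\le\eta\le1$:
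\begin{gather}
|\la_k-\gamma_k|\prec\frac1{N\rho_k},\qquad |m_N-m|\prec\frac1{N\eta},\qquad N\ip x{u_k}^2\prec1,\label{rig}\\
\big|\ip x{Gy}-\ip x{m(1+mA)^{-1}y}\big|\prec\Psi.\label{iso}
\end{gather}
\end{lemma}

\begin{proof}
For $A=0$ these are the rigidity estimate and the local semicircle law \cite{EYYr,EKYY}, and the isotropic law and isotropic delocalization \cite{BEKYY}.

Let $G_0$ be the resolvent of $H$. In the identity $G=G_0-G_0A(1+G_0A)^{-1}G_0$, the middle factor involves only a block of $G_0$ of bounded size. Replacing $G_0$ by $m$ gives \eqref{iso}. The bound on $m_N$ follows from interlacing.

Interlacing also gives rigidity, once outliers are excluded. For real $|E|\ge2+N^{-2/3+\xi}$ we have $|G_0(E)_{ij}|\prec N^{-1}\sum_l|\la_l(H)-E|^{-1}\prec1$. So $1+G_0(E)A$ is invertible and $E$ is not an eigenvalue of $H+A$. Finally, $\ip x{u_k}^2\le\eta\im\ip x{G(\la_k+\ii\eta)x}$ with $\eta=N^{-1+\xi}$ gives delocalization.
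\end{proof}

Since $\im[m(1+mA)^{-1}]=(\im m)\,|1+mA|^{-2}$, the bound \eqref{iso} implies
\begin{equation}\label{imiso}
\im\ip x{Gy}=(\im m)\big(\ip xy+O(|Ax|)\big)+O_\prec(\Psi).
\end{equation}
By rigidity, for $|j-k|\ge N^\xi$ both $|\la_j-\la_k|$ and $|\la_j-\gamma_k|$ are comparable to $|\gamma_j-\gamma_k|$ with overwhelming probability.

\subsection{The Gaussian divisible ensemble.}\label{sec:gde}
Let $N^{-2}\le t\le N^{-\e}$. We use a variant of the three moment matching in \cite{EYYb}. Let $\kappa_{ij}=\kappa_{ji}$ be independent variables, independent of $H$, equal to $0,1,2$ with probabilities $7\pi_{ij},1-8\pi_{ij},\pi_{ij}$, where $4\pi_{ij}\sigma_{ij}^2=t(1+\delta_{ij})/N$. Then $\E\kappa_{ij}^2=1-4\pi_{ij}$ and $\E\kappa_{ij}^3=1$. Let $\Gamma$ be an independent GOE matrix, with variances $(1+\delta_{ij})/N$, and set
$$\widetilde H=(\kappa_{ij}h_{ij})+\sqrt t\,\Gamma.$$
This is a generalized Wigner matrix, and
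\begin{equation}\label{match}
\E\tilde h_{ij}^p=\E h_{ij}^p\quad(p\le3),\qquad |\E\tilde h_{ij}^p-\E h_{ij}^p|\le C_p\,tN^{-p/2}\quad(p\ge4).
\end{equation}

In the rest of this section and in Sections 3--5, $A$ is a deterministic sparse matrix, $B_s$ is an independent symmetric Brownian motion with $B_1/\sqrt N$ distributed as $\Gamma$, and
$$W_s=(\kappa_{ij}h_{ij})+A+B_s/\sqrt N,\qquad 0\le s\le t.$$
Thus $W_t$ has the law of $\widetilde H+A$. Lemma \ref{ll} applies to $W_s/\alpha_s$, where $\alpha_s^2=1-(t-s)(1+1/N)$. All estimates below are uniform in $t$ and $A$.

\subsection{Overlaps at two times.}
The next lemma uses the Schur complement argument for deformed GOE matrices, as in \cite{LY,BHY}.

\begin{lemma}\label{prof}
Let $0\le s<s'\le t$, $\tau=s'-s$ and $\ell_k=\tau+1/(N\rho_k^2)$. The overlaps $O_{kj}=\ip{u_k(W_{s'})}{u_j(W_s)}$ satisfy
\begin{equation}\label{profile}
|O_{kj}|\prec\frac{\sqrt{\ell_k/N}}{(\rho_j+\rho_k+\ell_k)(|\phi_j-\phi_k|+\ell_k)}.
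\end{equation}
Consequently:
\begin{enumerate}
\item[(a)] $\max_j|O_{kj}|\prec(N\tau)^{-1/2}(\rho_k+\tau)^{-1}$;
\item[(b)] $\sum_jO_{kj}^2\,\rho_k/\rho_j\prec1$;
\item[(c)] if $\rho_l\le c_0\rho_k$, then $\sum_j|O_{kj}O_{lj}|\prec\sqrt{\ell_k\ell_l}/\rho_k$;
\item[(d)] if $\tau\le1/(N\rho_k^2)$, then $\sum_{|j-k|>L}O_{kj}^2\prec L^{-1/3}$ for $L\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide both matrices by $\alpha_{s'}$, which changes $\tau$ by a factor $1+o(1)$. Then $W_{s'}=W_s+\sqrt\tau\,\Gamma'$ with $\Gamma'$ an independent GOE. The eigenvalues $d_j$ of $W_s$ are rigid around $\alpha\gamma_j$, where $\alpha^2=1-\tau(1+1/N)$.

Fix a small $\xi>0$, and set $\ell=N^\xi/(N\rho_k^2)$ and $z=2\cos(\phi_k-\ii\ell)$. Then $m(z)=-e^{-\ell-\ii\phi_k}$, and
$$\eta\asymp N^\xi/(N\rho_k),\qquad\im m\asymp\rho_k,\qquad|z-\la_k(W_{s'})|\prec N^{2\xi}/(N\rho_k).$$
Moreover
$$w:=z+(1-\alpha^2)m=2\alpha\cos(\phi_k-\ii\ell'),\qquad \ell'=\ell-\log\alpha\asymp\ell+\tau,$$
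and $\im w\asymp\eta+\tau\im m\asymp\rho_k\ell'$.

In the eigenbasis of $W_s$, the Schur formula for the resolvent of $W_{s'}$ reads
$$1/G_{jj}=d_j+\sqrt\tau\,\Gamma'_{jj}-z-\tau\ip g{G^{(j)}g},$$
where $g$ is Gaussian with covariance $N^{-1}\mathrm{Id}$ and independent of the resolvent $G^{(j)}$ of the minor. We have $N\eta\im m\asymp N^\xi$. Gaussian concentration, interlacing and \eqref{rig} therefore give $\ip g{G^{(j)}g}=m+O_\prec(N^{-\xi/2}\im m)$. Also $\sqrt{\tau/N}\le CN^{-\xi/2}\sqrt{\eta\,\tau\im m}$. Hence $1/G_{jj}=d_j-w+O_\prec(N^{-\xi/2}\im w)$, and with overwhelming probability
$$O_{kj}^2\le\frac{|z-\la_k|^2}{\eta}\im G_{jj}\le \frac{N^{4\xi}\ell'}{N|d_j-w|^2}.$$
The product formula for a difference of cosines gives
$$|\alpha\gamma_j-w|\ge c(\rho_j+\rho_k+\ell')(|\phi_j-\phi_k|+\ell').$$
The right side is at least $cN^{2\xi/3}/(N\rho_j)$. For $\rho_j>c_0\rho_k$ it exceeds $c\rho_k\ell$, and otherwise it exceeds $c(\rho_k^2+\rho_k\ell)\ge cN^{-2/3+2\xi/3}$ by \eqref{sep}. By rigidity we may thus replace $d_j$ by $\alpha\gamma_j$. As $\xi$ is arbitrary, \eqref{profile} follows.

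Part (a) is immediate. In (b), the indices with $\rho_j>c_0\rho_k$ contribute $O(1)$. For the others, $O_{kj}^2\prec1/(N\rho_k^3)$ by \eqref{sep}, and the sum of $\rho_k/\rho_j$ over them is $O(N\rho_k^3)$.

For (c) and (d), note that by \eqref{q1} a sum over $j$ with weights $1/(N\rho_j^2)$ is comparable to an integral in $\phi$. In (c), one of $|\phi_j-\phi_k|$ and $|\phi_j-\phi_l|$ is at least $c\rho_k$, and the integral of the remaining factor is $O(\log N)$. In (d) the sum is $\prec\ell_k/\min_{|j-k|>L}|\phi_j-\phi_k|$, and this minimum is at least $cL^{1/3}/(N\rho_k^2)$ by \eqref{q1}.
\end{proof}

\section{Eigenvector moment flow and maximum principle}

\subsection{The flow with random initial signs.}
The matrix $W_{t/2}$ almost surely has simple spectrum. Let $(v_j)$ be an eigenbasis, and let $(\varsigma_j)$ be independent uniform signs. By \cite[Theorem 2.3]{BY}, we can realize $(W_s)_{t/2\le s\le t}$ as $\sum_k\la_k(s)u_k(s)u_k(s)^T$, where the eigenvalues do not collide and
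$$
\rd u_k=\sum_{l\ne k}\frac{\rd B'_{kl}}{\sqrt N(\la_k-\la_l)}u_l-\frac12\sum_{l\ne k}c_{kl}u_k\,\rd s,\qquad c_{kl}=\frac1{N(\la_k-\la_l)^2},\qquad u_k(t/2)=\varsigma_kv_k.
$$
The Brownian motions $B'_{kl}=B'_{lk}$ are independent of the signs and of the $\sigma$-field $\cF$ generated by $W_{t/2}$ and the eigenvalue path. The equation is linear, so
\begin{equation}\label{rad}
u_k(s)=\sum_jO_{kj}(s)\,\varsigma_jv_j,
\end{equation}
where $O(s)$ is orthogonal and does not depend on the signs. Given $\cF$, its generator is $\frac12\sum_{k<l}c_{kl}X_{kl}^2$, where the derivation $X_{kl}$ acts on the rows of $O$ by $O_k\mapsto O_l$, $O_l\mapsto-O_k$.

For $\cF$-measurable real numbers $w_j$, define
\begin{equation}\label{f}
p_{kl}=\sum_jO_{kj}O_{lj}w_j,\qquad f_s(k,l)=\E\big(p_{kk}p_{ll}+2\cdot1_{k\ne l}\,p_{kl}^2\,\big|\,\cF\big).
\end{equation}
These are the two-particle perfect matching observables of \cite{BYY}. We have $X_{kl}p_{kk}=2p_{kl}=-X_{kl}p_{ll}$, $X_{kl}p_{kl}=p_{ll}-p_{kk}$, and $X_{kl}p_{kj}=p_{lj}$ for $j\ne k,l$. It follows that $f$ solves the eigenvector moment flow $\partial_sf=\mathscr B(s)f$, with
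$$
\mathscr Bf(x,y)=\sum_{l\ne x}c_{xl}(1+2\delta_{ly})\big(f(l,y)-f(x,y)\big)+\sum_{l\ne y}c_{yl}(1+2\delta_{lx})\big(f(x,l)-f(x,y)\big).
$$
Let $U(s,s')$ be its propagator from time $s$ to time $s'$.

Fix unit vectors $q,q'$, and set
$$e_k=\min\big\{1,\ (Nt)^{-1/2}(\rho_k+t)^{-1}+|Aq|\big\}.$$
We claim that, for $0\le\beta\le1$,
\begin{equation}\label{super}
U(s,s')\big[(e_xe_y)^\beta\big](k,l)\prec(e_ke_l)^\beta.
\end{equation}
Indeed, the left side is \eqref{f} with $w_j=e_j^\beta$ and with $O$ replaced by the overlap matrix between times $s$ and $s'$. Since $w\ge0$, it is at most $3\E(p_{kk}p_{ll}|\cF)$. As $e_j\le e_k(1+\rho_k/\rho_j)$, Jensen's inequality and Lemma \ref{prof}(b) give $p_{kk}\prec e_k^\beta$.

\subsection{Maximum principle.}
The next proof is a weighted version of the argument in \cite[Section 4]{BY}.

\begin{proposition}\label{var}
Let $w_j=N\ip q{v_j}\ip{q'}{v_j}-\ip q{q'}$. At time $t$, for $k\ne l$,
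$$\E(p_{kk}^2|\cF)\prec e_k^2,\qquad\E(p_{kl}^2|\cF)\prec e_ke_l\le e_k.$$
\end{proposition}

\begin{proof}
Both bounds follow from $|f_t(k,l)|\prec e_ke_l$ for all $k,l$. Delocalization gives $\|p\|\prec1$, so $|f_s|\prec1$.

\smallskip\noindent\emph{First step: local averages.}
Fix a small $\xi>0$ and let $\tau=N^{-\xi}t$. Call a site $x$ \emph{active} if $N\tau(\rho_x+\tau)^2\ge N^\xi$. At an inactive site, $e_x\ge N^{-2\xi}$. For active $x$, set
$$\eta_x=\tau(\rho_x+\tau),\qquad z_x=\alpha_s(\gamma_x+\ii\eta_x),\qquad a_{xl}=\frac{|\la_l-z_x|^{-2}}{\sum_j|\la_j-z_x|^{-2}}.$$
Then $\im m(\gamma_x+\ii\eta_x)\asymp\rho_x+\tau$ and $\eta_x\ge cN^{\xi/3}/(N\rho_x)$. By \eqref{rig},
$$\sum_j|\la_j-z_x|^{-2}\asymp N/\tau,\qquad|\la_x-z_x|\le2\im z_x.$$
By a fine time grid and Weyl's inequality, these bounds hold for all $s\in[t/2,t]$ on an event in $\cF$ of overwhelming probability. On this event,
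\begin{equation}\label{rates}
Ra_{xl}\le c_{xl}\quad(l\ne x),\qquad a_{xl}\le CN^{3\xi}e_x^2,\qquad\text{where }R=c/\tau .
\end{equation}
Let $\E_\varsigma$ be the average over the signs. By \eqref{rad}, \eqref{rig} and \eqref{imiso},
\begin{equation}\label{av}
\sum_la_{xl}p_{ll}=\E_\varsigma\frac{\im\ip q{G(z_x)q'}}{\im m_N(z_x)}-\ip q{q'}\prec N^{2\xi}e_x,
\end{equation}
where $G$ is the resolvent of $W_s$.

Define a Markov kernel $\Pi(s)$ on pairs as follows. Suppose $\rho_x\ge\rho_y$, so that $e_x\le e_y$; the other case is symmetric. Set $\Pi f(x,y)=\sum_la_{xl}f(l,y)$ if $x$ is active, and $\Pi f(x,y)=f(x,y)$ otherwise. In the first case we use \eqref{rates}, \eqref{av} and $\sum_lp_{ly}^2\prec1$. In the second we use $|f|\prec1$. In both cases,
\begin{equation}\label{Pi}
|\Pi f_s(x,y)|\prec N^{4\xi}\big(e_xf_s(y,y)^{1/2}+e_x^2\big).
\end{equation}

\smallskip\noindent\emph{Second step: iteration.}
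By \eqref{rates}, $\mathscr B-R(\Pi-1)$ is a Markov generator. So the propagator $U'$ of $\mathscr B-R\Pi$ is nonnegative, has row sums $e^{-R(s'-s)}$, and satisfies $U'\le U$ entrywise. Duhamel's formula gives
\begin{equation}\label{duh}
|f_{s'}|\le e^{-R(s'-s_0)}\|f_{s_0}\|_\infty+R\int_{s_0}^{s'}U(s,s')|\Pi f_s|\,\rd s .
\end{equation}
Let $\beta_j=1-2^{-j}$ and $t_j=t(1-2^{-j-1})$. We prove by induction on $j$ that $|f_s(k,l)|\prec(e_ke_l)^{\beta_j}$ uniformly in $s\in[t_j,t]$. The case $j=0$ is known. If the claim holds for $j$, then \eqref{Pi} and $e_x\le e_y$ give
$$|\Pi f_s(x,y)|\prec N^{4\xi}e_xe_y^{\beta_j}\le N^{4\xi}(e_xe_y)^{\beta_{j+1}},\qquad s\ge t_j.$$
Apply \eqref{duh} with $s_0=t_j$ and $s'\ge t_{j+1}$. The first term is negligible because $Rt=cN^\xi$. By \eqref{super}, the second is $\prec N^{5\xi}(e_ke_l)^{\beta_{j+1}}$. Since $\xi$ is arbitrary, the induction is complete. Finally $e_k\ge N^{-1}$, so taking $j$ large proves the proposition.
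\end{proof}

\subsection{Low frequencies.}
From now on $k_1,\dots,k_n$ are distinct indices, $q_1,\dots,q_n$ are unit vectors and $\om_1,\dots,\om_n\ge0$. For any symmetric matrix we write
$$r_b=\rho_{k_b},\qquad Z_b=\sqrt N\ip{q_b}{u_{k_b}},\qquad\Delta_b=\cos(\om_bZ_b)-e^{-\om_b^2/2}.$$
We call $b$ \emph{high} if $\om_b>N^\e$, and \emph{low} otherwise.

\begin{proposition}\label{low}
Suppose that $b=1$ is low, and that $\om_br_b\sqrt{Nt}\le N^\e$ for every high $b$. Then, with $e=e_{k_1}$ defined using $q=q_1$,
$$\E\Big(\prod_b\Delta_b(W_t)\,\Big|\,\cF\Big)\prec N^{4\e}e.$$
\end{proposition}

\begin{proof}
After expanding the factors with $b\ge2$, it suffices to treat $\Delta_1\exp(\ii\sum_{b\ge2}\om_b'Z_b)$ with $\om_b'\in\{0,\pm\om_b\}$. Put $z_j^b=\sqrt N\ip{q_b}{v_j}\prec1$ and
$$a_j=\om_1O_{k_1j}z_j^1,\qquad x_j=\sum_{b\ge2\text{ low}}\om'_bO_{k_bj}z_j^b,\qquad y_j=\sum_{b\text{ high}}\om'_bO_{k_bj}z_j^b.$$
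By \eqref{rad}, the average over the signs equals $\frac12(\varphi(1)+\varphi(-1))-e^{-\om_1^2/2}\varphi(0)$, where
$$\varphi(s)=\prod_j\cos(sa_j+x_j+y_j).$$
For real $x,y$ we have $|\sin(x+y)-x\cos(x+y)|\le C(x^2+|y|)$. Hence, for $|s|\le1$,
$$\varphi'(s)=-(sS_1+S_2)\varphi(s)+O(S_3),$$
with
$$S_1=\sum_ja_j^2,\qquad S_2=\sum_ja_jx_j,\qquad S_3=\sum_j|a_j|(a_j^2+x_j^2+|y_j|).$$
If $|S_2|\le1$, integration gives $\varphi(\pm1)=e^{-S_1/2\mp S_2}\varphi(0)+O(S_3)$. So the average over the signs is
$$O\big(|S_1-\om_1^2|+S_2^2+S_3\big),$$
and this bound is trivial if $|S_2|>1$.

Apply Proposition \ref{var} with $(q,q')=(q_1,q_b)$. It gives $\E(|S_1-\om_1^2|\,|\cF)\prec N^{2\e}e$ and $\E(S_2^2|\cF)\prec N^{4\e}e$. Lemma \ref{prof}(a) gives $\max_j|a_j|\prec N^\e e$, so that $\sum_j|a_j|(a_j^2+x_j^2)\prec N^{3\e}e$.

It remains to bound $\sum_j|a_jy_j|$. If $b$ is high, then $t<1/(Nr_b^2)\le N^{-1/3}\le r_1$. If also $Ntr_1^2\le c_0^{-2}$, then $e\ge c$ and the proposition is trivial. Otherwise $r_b\le c_0r_1$, $\ell_{k_1}\asymp t$ and $\ell_{k_b}\asymp1/(Nr_b^2)$. Lemma \ref{prof}(c) and $Nr_b^3\ge1$ then give
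$$\om_b\sum_j|O_{k_1j}O_{k_bj}|\prec\frac{N^\e}{Nr_b^2r_1}\le\frac{N^\e r_b}{r_1}\le\frac{N^\e}{r_1\sqrt{Nt}}\le CN^\e e.$$
Thus $\sum_j|a_jy_j|\prec N^{2\e}e$.
\end{proof}

\section{High frequencies}

The law of $W_t$ changes little under small rotations that almost commute with $W_0$. Such rotations move the eigenvectors and preserve the spectrum. We use them to integrate by parts.

\begin{proposition}\label{high}
Suppose that
$$Ntr_1^2\le1,\qquad\om_1r_1\sqrt{Nt}\ge N^\e,\qquad\om_b\le\om_1\max(1,r_1/r_b)\quad\text{for all }b.$$
Then for any measurable function $\psi$ of the spectrum with $|\psi|\le1$, and any $D>0$,
$$\E\Big(\psi(W_t)\prod_b\cos\big(\om_bZ_b(W_t)\big)\Big)=O(N^{-D}).$$
\end{proposition}

\begin{proof}
By pigeonhole, there is $\xi\in\{100^{-j}\e:2\le j\le n+2\}$ such that every $b$ is either \emph{near}, meaning $r_b\ge N^{-\xi}r_1$, or \emph{far}, meaning $r_b\le N^{-100\xi}r_1$. For near $b$ we have $\om_b\le N^\xi\om_1$.

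Write $W=W_t=V+\sqrt t\,\Gamma$ with $V=W_0$. Let $(v_j)$ be an eigenbasis of $V$, and $O_{kj}=\ip{u_k}{v_j}$. Let $J'\subset J$ be the sets of indices within distance $N^{9\xi}$ and $N^{12\xi}$ of $k_1$. For $x=(x_{jl})_{j<l\in J}$, define
$$R_x=\exp\Big(\sum_{j<l\in J}x_{jl}(v_jv_l^T-v_lv_j^T)\Big),\qquad x_0=N^{-100\xi}r_1\sqrt{Nt}\le N^{-100\xi}.$$

\smallskip\noindent\emph{First step: change of variables.}
Given $V$, the density of $W$ is proportional to $\exp(-\frac N{4t}\Tr(W-V)^2)$. So for bounded $F$ and real $x$,
\begin{equation}\label{cm}
\E(F(W)|V)=\E\big(F(R_xWR_x^T)L_x\,|\,V\big),\qquad\log L_x=\frac N{2\sqrt t}\Tr(\Gamma\Xi)-\frac N{4t}\Tr\Xi^2,
\end{equation}
where $\Xi=R_x^{-1}VR_x-V$. This matrix is supported on the block $J$.

By rigidity and \eqref{q2}, the eigenvalues of $V$ in this block lie in an interval of length $N^{13\xi}/(Nr_1)$, with overwhelming probability. We restrict to such $V$. Then, for complex $x$ with $\|x\|_\infty\le2x_0$,
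$$\|\Xi\|_{\rm HS}\le C|J|x_0\frac{N^{13\xi}}{Nr_1}\le CN^{-75\xi}\sqrt{t/N}.$$
In particular $\E(L_x^2|V)\le C$ for real $x$. With overwhelming probability, the block $J$ of $\Gamma$ has Hilbert--Schmidt norm at most $N^{13\xi-1/2}$, and then $|\log L_x|\le1$ on the whole polydisc.

We average \eqref{cm} over $x$ with a probability density $\prod_{j<l}x_0^{-1}\varpi(x_{jl}/x_0)$, where $\varpi$ is a fixed smooth function supported in $[-1,1]$. We expand the cosines and absorb the resulting signs into the $u_{k_b}$. By Cauchy--Schwarz, it suffices to prove that with overwhelming probability
\begin{equation}\label{osc}
\int e^{\ii\Phi(x)}L_x\prod_{j<l}\varpi(x_{jl}/x_0)\frac{\rd x_{jl}}{x_0}=O(N^{-D}),
\end{equation}
where
$$\Phi(x)=\sqrt N\sum_l\ip{y_l}{R_xv_l},\qquad y_l=\sum_b\om_bO_{k_bl}\,q_b.$$

\smallskip\noindent\emph{Second step: the phase is not stationary.}
All bounds in this step hold with overwhelming probability. If $b$ is far and $j\in J$, then $\rho_j\asymp r_1$, since $\hat k_1\ge N^{300\xi}$. So \eqref{profile} and \eqref{sep} give
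$$\om_b|O_{k_bj}|\prec\frac{\om_1}{Nr_b^2r_1}\le\om_1\frac{r_b}{r_1}\le N^{-100\xi}\om_1.$$
Therefore
\begin{equation}\label{ybound}
\sum_{l\in J}|y_l|^2\le CN^{2\xi}\om_1^2.
\end{equation}
By Lemma \ref{prof}(d), $\sum_{l\in J'}O_{k_1l}O_{k_bl}=\delta_{1b}+O_\prec(N^{-3\xi/2})$ for every $b$. Using this for near $b$ and the previous bound for far $b$, we get
$$\sum_{l\in J'}O_{k_1l}\,y_l=\om_1q_1+o(\om_1).$$
Hence some $l\in J'$ has $|y_l|^2\ge cN^{-9\xi}\om_1^2$.

Next, simultaneously for all $y$ in the span of the $q_b$,
\begin{equation}\label{frame}
N\ip y{v_j}^2\prec|y|^2,\qquad\sum_{j\in J}N\ip y{v_j}^2\ge cN^{23\xi/2}|y|^2.
\end{equation}
The first bound is delocalization. For the second, let $j_0$ be the midpoint of $J$ and $\eta=N^{23\xi/2}/(N\rho_{j_0})$. Apply \eqref{imiso} to $V/\alpha_0$, with eigenvalues $d_j$, and to an orthonormal basis of the span. This gives
$$\sum_jN\ip y{v_j}^2\frac{\eta^2}{(d_j-\gamma_{j_0})^2+\eta^2}\ge cN\eta\rho_{j_0}|y|^2=cN^{23\xi/2}|y|^2.$$
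By \eqref{q2}, the terms with $j\notin J$ contribute $O_\prec(N^{11\xi}|y|^2)$, which proves \eqref{frame}.

We have $\partial_{x_{jl}}\Phi(0)=\sqrt N(\ip{y_l}{v_j}-\ip{y_j}{v_l})$. For the index $l$ found above, \eqref{ybound} and \eqref{frame} give
$$\sum_{j\in J}N\big(\ip{y_l}{v_j}-\ip{y_j}{v_l}\big)^2\ge cN^{5\xi/2}\om_1^2-O_\prec(N^{2\xi}\om_1^2)\ge\om_1^2.$$
So there is a coordinate $x_*$ of $x$ with $|\partial_{x_*}\Phi(0)|\ge N^{-7\xi}\om_1$.

\smallskip\noindent\emph{Third step: integration by parts.}
For complex $\|x\|_\infty\le1/|J|$ we have $\|R_x-1\|_{\rm HS}\le C$. So \eqref{ybound} and \eqref{frame} give $|\Phi(x)-\Phi(0)|\le N^{8\xi}\om_1$. By Cauchy's estimates, the derivatives of order $p\ge1$ of $\Phi$ on the cube $\|x\|_\infty\le x_0$ are $O(N^{8\xi}|J|^p\om_1)$. Put $\Lambda=N^{-7\xi}x_0\om_1\ge N^{\e/2}$. On the cube,
$$|x_0\partial_{x_*}\Phi|\ge\Lambda/2,\qquad|(x_0\partial_{x_*})^p\Phi|\le C_p\Lambda\quad(p\ge2),\qquad|(x_0\partial_{x_*})^pL_x|\le C_p.$$
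Integrating by parts $p$ times in $x_*$ alone bounds \eqref{osc} by $C_p\Lambda^{-p}$.
\end{proof}

\section{Level repulsion with a small Gaussian component}

Estimates of the following type were proved in \cite{LY} in the bulk, and in \cite{APSSS} for $t$ of order one. We need one that is uniform in $k$ and $t$.

\begin{proposition}\label{rep}
For $0<\delta\le1/(N\rho_k)$, the eigenvalues of $W_t$ satisfy
$$\P(\la_{k+1}-\la_k\le\delta)\prec\delta^2\big(N^2\rho_k^2+N/t\big).$$
\end{proposition}

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{proof}
Given $V=W_0$, the ordered eigenvalues have a density proportional to
$$\mathsf p(\la)=\prod_{i<j}(\la_j-\la_i)\,e^{-\frac N{4t}|\la|^2}\,\mathcal I(\la),\qquad\mathcal I(\la)=\int_{{\rm O}(N)}e^{\frac N{2t}\Tr(VR\,{\rm diag}(\la)R^T)}\rd R.$$
The function $\mathcal I$ is symmetric and convex, so $(\partial_j-\partial_i)\mathcal I\ge0$ when $\la_j\ge\la_i$. With $x=\la_j-\la_i>0$, this gives
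$$(\partial_j-\partial_i)\log\mathsf p\ge\frac2x-\frac{Nx}{2t}-\sum_{l\ne i,j}\frac x{(\la_j-\la_l)(\la_i-\la_l)}.$$
Let $\eta=1/(N\rho_k)$ and $w(x)=\frac{x}{x^2+\delta^2}\chi(x/\eta)$. Since $\mathsf p$ vanishes when two eigenvalues coincide,
$$\sum_{i\le k<j}\int(\partial_j-\partial_i)\big(w(\la_j-\la_i)\mathsf p\big)\,\rd\la=0.$$
Hence
\begin{equation}\label{ibp}
\E\sum_{i\le k<j}2\Big(w'(x)+\frac{w(x)}x\Big)+\E\,\mathcal T\le\frac N{2t}\,\E\sum_{i\le k<j}xw(x),
\end{equation}
where $\mathcal T$ is the sum of the terms involving three eigenvalues. A direct computation gives
$$w'(x)+\frac{w(x)}x\ge\frac{2\delta^2\chi(x/\eta)}{(x^2+\delta^2)^2}-\frac C{\eta^2}1_{x\le2\eta},\qquad xw(x)\le1_{x\le2\eta}.$$

Each triple of indices in $\mathcal T$ has one index on one side of the gap between $k$ and $k+1$, and two on the other side. Let $y<x$ be the distances from the single eigenvalue to the other two. The triple occurs twice, and contributes
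$$\frac{xw(x)}{y(x-y)}-\frac{yw(y)}{x(x-y)}=\frac{h(x)-h(y)}{xy(x-y)},\qquad h(x)=x^2w(x).$$
The function $h$ increases on $[0,\eta]$ and vanishes beyond $2\eta$, with $0\le h(y)\le y$ and $|h'|\le C$. So the contribution is nonnegative unless $x>\eta$ and $y<2\eta$. In that case it is at least $-C/x^2$, as one sees by separating $y\le x/2$ from $y>x/2$.

Keeping only the pair $(k,k+1)$ among the positive terms of \eqref{ibp}, we obtain
$$\frac{\P(\la_{k+1}-\la_k\le\delta)}{\delta^2}\le C\,\E\sum_{i\le k<j}1_{\la_j-\la_i\le2\eta}\Big(\frac Nt+\sum_{a\in\{i,j\}}\sum_l\frac1{(\la_l-\la_a)^2+\eta^2}\Big).$$
By rigidity, only indices $i,j$ within $N^\xi$ of $k$ contribute, for any $\xi>0$. By \eqref{q2}, the inner sums are then $O_\prec(N^{\xi}\eta^{-2})$.
\end{proof}

Following Tao and Vu \cite{TV11}, we measure gaps by
$$Q_k=\sum_{l\ne k}(\la_l-\la_k)^{-2}\in(0,\infty].$$
Let $g$ be the distance from $\la_k$ to the other eigenvalues. Rigidity and \eqref{q2} give $Q_k\prec g^{-2}+N^2\rho_k^2$. We apply Proposition \ref{rep} at $k-1$ and $k$. For $N^{-1/4}\le\vt\le1$ and $\delta=\vt/(N\rho_k)$, this yields
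\begin{equation}\label{Qtail}
\P\big(4\delta^2Q_k(W_t)\ge1\big)\prec\vt^2\Big(1+\frac1{Nt\rho_k^2}\Big).
\end{equation}

\section{A comparison theorem with signed measures}

\subsection{Statement.}
Consider parameters
\begin{equation}\label{par}
N^{-1/4}\le\vt_b\le1,\qquad\delta_b=\frac{\vt_b}{Nr_b},\qquad0\le\om_b\le N^{1/2-4\e}\vt_b^2,
\end{equation}
and the observable
\begin{equation}\label{F}
F=\prod_{b=1}^n\psi_b(\delta_b^2Q_{k_b})\big(\cos(\om_bZ_b)-c_b\big),
\end{equation}
where $c_b\in[0,1]$ and $\psi_b$ is either $\chi$ or $\chi-\chi(4\,\cdot)$. This is a bounded smooth function of the matrix, because it vanishes near every matrix for which some $\la_{k_b}$ is multiple. Define
\begin{gather*}
\Omega=1+\sum_b(1+\om_b)\frac{r_b}{\vt_b},\qquad t_0=N^{-5\e}\Big(\Omega^4+\frac1N\sum_b\om_b^4\Big)^{-1},\\
\theta_{ij}=N^{-\e}\Big(\Omega+\sum_b\om_b\big(|q_b(i)|+|q_b(j)|\big)\Big)^{-1}.
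\end{gather*}
By \eqref{par}, $N^{-1/2+\e}\le\theta_{ij}\le N^{-\e}$.

\begin{theorem}\label{comp}
For every $D>0$ there is $M$ such that the following holds. Let $N^{-2}\le t\le t_0$, and let $\widetilde H$ be as in Section \ref{sec:gde}. There is a finitely supported signed measure $\nu$ on sparse matrices, of total mass $1+O(N^{-D})$ and total variation at most $2$, such that
\begin{equation}\label{compeq}
\E F(H)=\int\E F(\widetilde H+A)\,\nu(\rd A)+O(N^{-D}).
\end{equation}
Moreover, for every unit vector $q$,
\begin{equation}\label{Aq}
\int|Aq|\,|\nu|(\rd A)\le CN^{3\e}\Big(N^{-1/2}+\frac tN\max_b\om_b^3\Big).
\end{equation}
\end{theorem}

\subsection{Regularity of the observable.}

\begin{lemma}\label{reg}
Let $H'$ be a generalized Wigner matrix and $i\le j$. Let $E$ have entries $1$ at $(i,j)$ and $(j,i)$, and $0$ elsewhere. With overwhelming probability, for every sparse $A$ with $|A_{i'j'}|\le3\theta_{i'j'}$ for all $i',j'$, and every $p\ge1$,
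$$\Big|\partial_\zeta^pF(H'+A+\zeta E)\big|_{\zeta=0}\Big|\le C_p(N^{\e/2}\theta_{ij})^{-p}.$$
\end{lemma}

\begin{proof}
We may assume that $H'+A$ satisfies $\delta_b^2Q_{k_b}\le2$ for all $b$, since otherwise $F$ vanishes in a neighbourhood. Fix $b$ and drop it from the notation. It suffices to show that $\delta^2Q_k$ and $\cos(\om Z)$ extend to bounded analytic functions on the disc $|\zeta|\le N^{\e/2}\theta_{ij}$. Cauchy's estimates and the chain rule then conclude.

Let $z$ lie on the circle $|z-\la_k|=\delta/4$, which encloses no other eigenvalue. Then $\sum_l|\la_l-z|^{-2}\le C\delta^{-2}$. Let $z'=\gamma_k+\ii N^\xi/(N\rho_k)$, and let $x,y$ be $q$ or coordinate vectors. By \eqref{rig} and \eqref{q2},
$$|\ip x{(G(z)-G(z'))y}|\prec\frac1N\sum_l\frac{|z-z'|}{|\la_l-z||\la_l-z'|}\prec N^{C\xi}\Big(\frac1{N\delta}+\rho_k\Big).$$
Also $\Psi(z')\le C\rho_k\le C/(N\delta)$, and $\om|Aq|\le C$ by the definition of the $\theta$'s. As $\xi$ is arbitrary, \eqref{iso} gives, for $a,a'\in\{i,j\}$,
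\begin{equation}\label{Gb}
|G_{aa'}(z)|\prec1+\frac1{N\delta},\qquad\om|(G(z)q)(a)|\prec1+\frac\om{N\delta}+\om|q(a)|.
\end{equation}
By the definition of $\theta_{ij}$, the product of $|\zeta|$ with either right side is $O(N^{-\e/2})$.

Hence the resolvent $G^\zeta=G-\zeta GE(1+\zeta GE)^{-1}G$ of $H'+A+\zeta E$ exists on the circle. The Riesz projection $P_\zeta=-\frac1{2\pi\ii}\oint G^\zeta\,\rd z$ is analytic in $\zeta$ and has rank one. Let $u=u_k(H'+A)$. We have $Gu=u/(\la_k-z)$ and $|u(a)|\prec N^{-1/2}$, so
$$|\ip u{P_\zeta u}-1|\prec\frac{|\zeta|}{N\delta}\le N^{-\e/2},\qquad\om\sqrt N|\ip q{(P_\zeta-P_0)u}|\prec N^{-\e/2}.$$
The analytic function $Z(\zeta)=\sqrt N\ip q{P_\zeta u}\ip u{P_\zeta u}^{-1/2}$ equals $\pm Z(H'+A+\zeta E)$ for real $\zeta$. Since $|Z(0)|\prec1$ and $\om|\zeta|/(N\delta)\le N^{-\e/2}$, we get $\om|Z(\zeta)-Z(0)|\prec N^{-\e/2}$. So $\cos(\om Z(\zeta))$ is bounded.

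Next,
$$|\Tr(G^\zeta-G)|\le C|\zeta|\max_{a,a'}|(G^2)_{aa'}|\prec\frac{|\zeta|}{N\delta^2}\le \frac{N^{-\e/2}}\delta.$$
The eigenvalue $\la(\zeta)$ inside the circle therefore satisfies
$$\la(\zeta)-\la_k=-\frac1{2\pi\ii}\oint(z-\la_k)\Tr(G^\zeta-G)\,\rd z=o(\delta).$$
The function $Q_k$ extends as $\frac1{2\pi\ii}\oint(z-\la(\zeta))^{-2}\Tr G^\zeta\,\rd z$. Replacing $G^\zeta$ by $G$ in this integral costs $o(\delta^{-2})$, and leaves $\sum_{l\ne k}(\la_l-\la(\zeta))^{-2}=O(\delta^{-2})$.
\end{proof}

\subsection{Proof of Theorem \ref{comp}.}
\emph{First step: the measure.} Fix a large integer $K$. For an entry $(i,j)$, define $\mu_0,\dots,\mu_K$ by the identity of formal power series
$$\sum_{p\le K}\mu_p\frac{s^p}{p!}=\frac{\E e^{sh_{ij}}}{\E e^{s\tilde h_{ij}}}\pmod{s^{K+1}}.$$
By \eqref{match}, $\mu_0=1$, $\mu_1=\mu_2=\mu_3=0$, and $|\mu_p|\le CtN^{-p/2}$ for $p\ge4$. Inverting a fixed Vandermonde matrix, we find a signed measure $\nu_{ij}$ on $\{0,\theta_{ij}/K,\dots,\theta_{ij}\}$ with moments $\mu_0,\dots,\mu_K$. Its total variation distance $w_{ij}$ from the unit mass at $0$ satisfies
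$$w_{ij}\le C\max_{4\le p\le K}tN^{-p/2}\theta_{ij}^{-p}\le CtN^{-2}\theta_{ij}^{-4}.$$
By construction, the law of $\tilde h_{ij}$ convolved with $\nu_{ij}$ has the same first $K$ moments as $h_{ij}$.

Since $\sum_i|q_b(i)|^4\le1$ and $t\le t_0$, we have $\sum_{i\le j}w_{ij}\le CN^{-\e}$. So a product of any of the $\nu_{ij}$, viewed as a measure on symmetric matrices, has total variation at most $2$. The matrices with more than $M$ nonzero entries carry total variation at most $C_MN^{-\e M/2}$. We choose $M$ so large that this is $O(N^{-D-2})$, and let $\nu$ be the full product with those matrices removed. Then
$$\int|Aq|\,\rd|\nu|\le2\sum_{i\le j}w_{ij}\theta_{ij}\big(|q(i)|+|q(j)|\big)\le\frac{Ct}{N^2}\sum_{i,j}\theta_{ij}^{-3}|q(i)|.$$
This gives \eqref{Aq}, because $t\Omega^3\le1$, $\sum_i|q(i)|\le\sqrt N$ and $\sum_i|q_b(i)|^3\le1$.

\smallskip\noindent\emph{Second step: replacement.} Take $\widetilde H$ independent of $H$. We replace the entries one at a time, changing $h_{ij}$ into $\tilde h_{ij}+x$ and integrating $x$ against $\nu_{ij}$. Consider one step. Let $A$ collect the variables $x$ of the previous steps. Up to an error $O(N^{-D-2})$ we may assume it has at most $M$ nonzero entries. Let $H^\circ$ be the current mixture of $H$ and $\widetilde H$ with the entry $(i,j)$ set to zero, and $\varphi(y)=F(H^\circ+A+yE)$. We must show that
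\begin{equation}\label{swap}
\int\E\varphi(\tilde h_{ij}+x)\,\nu_{ij}(\rd x)-\E\varphi(h_{ij})=O(N^{-D-2}).
\end{equation}
The matrix $H^\circ+h_{ij}E$ is a generalized Wigner matrix, and $|h_{ij}|,|\tilde h_{ij}|\le\theta_{ij}$ with overwhelming probability. Apply Lemma \ref{reg} to the perturbations $A+(y-h_{ij})E$, with $M+2$ in place of $M$. It shows that the event
$$\sup_{|y|\le2\theta_{ij}}|\varphi^{(p)}(y)|\le C_p(N^{\e/2}\theta_{ij})^{-p}\qquad\text{for }1\le p\le K+1$$
has overwhelming probability. This event depends only on $H^\circ$, and its complement is negligible since $F$ is bounded.

On this event, expand $\varphi$ at $0$ to order $K$. The polynomial parts cancel exactly in \eqref{swap}, because their coefficients are independent of $h_{ij}$ and $\tilde h_{ij}$. The remainder is $O(N^{-\e(K+1)/2})$ when $|h_{ij}|,|\tilde h_{ij}|\le\theta_{ij}$. The remaining values of $h_{ij},\tilde h_{ij}$ contribute negligibly, by the moment assumption. Taking $K$ large proves \eqref{swap}, and summing over the entries gives \eqref{compeq}. \qed

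\section{Proof of the main results}

\subsection{Proof of Theorem \ref{lr}.}
Let $N^{-1/4}\le\vt\le1$ and $\delta=\vt/(N\rho_k)$. Apply Theorem \ref{comp} with $n=1$, $\om_1=0$, $F=\chi(\delta^2Q_k)$ and $t=t_0=N^{-5\e}(1+\rho_k/\vt)^{-4}$. Since $\nu$ has mass $1+O(N^{-D})$, \eqref{compeq} also holds for $1-F$. We have
$$\frac1{Nt\rho_k^2}\le CN^{5\e}\Big(\frac1{N\rho_k^2}+\frac{\rho_k^2}{N\vt^4}\Big)\le CN^{5\e}.$$
So \eqref{Qtail} gives
\begin{equation}\label{QH}
\E\big(1-\chi(\delta^2Q_k(H))\big)\le N^{6\e}\vt^2.
\end{equation}
If $\la_{k+1}-\la_k\le\delta/2$, then $\chi(\delta^2Q_k)=0$. As $\e$ is arbitrary, the theorem follows. \qed

\subsection{The characteristic function.}
Let $\mathcal D$ be the set of powers of $2$ in $[N^{-1/4},1]$. For $\vt\in\mathcal D$ and $\delta=\vt/(Nr_b)$, define
$$\chi_{b,1}=\chi(\delta^2Q_{k_b}),\qquad\chi_{b,\vt}=\chi(\delta^2Q_{k_b})-\chi(4\delta^2Q_{k_b})\quad(\vt<1).$$
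These functions are nonnegative, and their sum over $\vt$ telescopes and is at most $1$. By \eqref{QH}, for the matrix $H$,
\begin{equation}\label{mass}
\E\chi_{b,\vt}\le CN^{6\e}\vt^2,\qquad\E\Big(1-\sum_{\vt\in\mathcal D}\chi_{b,\vt}\Big)\le CN^{-1/2+6\e}.
\end{equation}

\begin{proposition}\label{key}
If $\vt_b\in\mathcal D$ and $\om_b\le N^{1/2-4\e}\vt_b^2$ for all $b$, then
$$\Big|\E\prod_b\chi_{b,\vt_b}(H)\Delta_b(H)\Big|\le N^{-1/2+30\e}.$$
\end{proposition}

\begin{proof}
The product $F$ has the form \eqref{F}. We apply Theorem \ref{comp} with a time that depends on the frequencies.

\smallskip\noindent\emph{Case 1: some high $b$ has $\om_br_b\sqrt{Nt_0}\ge N^\e$.}
Relabel so that $b=1$ maximizes $\om_br_b$ among the high indices. Take $t=N^{2\e}/(N\om_1^2r_1^2)$, which lies in $[N^{-2},t_0]$. The hypotheses of Proposition \ref{high} hold, and they still hold if some $\om_b$ with $b\ge2$ are set to zero. Expand $\prod_b\Delta_b$ and note that $e^{-\om_1^2/2}$ is negligible. We get $\E F(\widetilde H+A)=O(N^{-D})$ for every sparse $A$, and hence $\E F(H)=O(N^{-D})$.

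\smallskip\noindent\emph{Case 2: every high $b$ has $\om_br_b\sqrt{Nt_0}<N^\e$.}
For high $b$ we then have
$$t_0\Big(\frac{\om_br_b}{\vt_b}\Big)^4\le N^{2\e}\frac{\om_b^2r_b^2}{N\vt_b^4}\le N^{-6\e},\qquad\frac{t_0\om_b^4}N\le N^{2\e}\frac{\om_b^2}{N^2r_b^2}\le N^{-6\e}.$$
Comparing with the definition of $t_0$, we find
$$t_0\ge cN^{-9\e}\Big(1+\sum_{b\text{ low}}\frac{r_b}{\vt_b}\Big)^{-4}.$$
A high index forces $t_0\le N^{-1/3}$, so at least one index is low. Relabel so that $b=1$ maximizes $r_b/\vt_b$ among the low indices, and take
$$t=t_0\ge cN^{-9\e}\min(1,\vt_1/r_1)^4.$$
As in the proof of Theorem \ref{lr}, \eqref{Qtail} gives $\E\chi_{1,\vt_1}(W_t)\prec N^{9\e}\vt_1^2$. The cutoffs are $\cF$-measurable, so Proposition \ref{low} yields
$$|\E F(\widetilde H+A)|\prec N^{13\e}\Big(\frac{\vt_1^2}{\sqrt{Nt}\,(r_1+t)}+|Aq_1|\Big).$$
If $\vt_1\le r_1$, the fraction is at most $\vt_1^2/(r_1\sqrt{Nt})\le CN^{-1/2+5\e}$. Otherwise it is at most $(Nt^3)^{-1/2}\le CN^{-1/2+14\e}$. Finally, $t\om_b^2\le N^{2\e}$ and $\om_b\le\sqrt N$ for every $b$. So \eqref{Aq} gives $\int|Aq_1|\,\rd|\nu|\le CN^{-1/2+5\e}$. Integrating against $\nu$ completes the proof.
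\end{proof}

\subsection{Proof of Theorem \ref{main}.}
We use Esseen's smoothing method, with a frequency cutoff that depends on the gap. Since $|Z_{ab}|\le\sqrt N$, we may assume that $I_{ab}\subset[-N,N]$. For a function $f$ on $\R^N$ and a standard Gaussian vector $g$, write
$$[f]_b=\tfrac12\big(f(\sqrt Nu_{k_b})+f(-\sqrt Nu_{k_b})\big)-\E f(g).$$
If $f(y)=\int e^{\ii\ip xy}\mu(\rd x)$, then
\begin{equation}\label{four}
[f]_b=\int\Big(\cos\big(\sqrt N\ip x{u_{k_b}}\big)-e^{-|x|^2/2}\Big)\mu(\rd x).
\end{equation}
The integrand is $\Delta_b$ with $\om_b=|x|$ and $q_b=x/|x|$.

Let $f_b(y)=\prod_a1_{I_{ab}}(\ip{q_{ab}}y)$. The difference of probabilities in the theorem equals
$$\E\prod_b\big([f_b]_b+\E f_b(g)\big)-\prod_b\E f_b(g).$$
So it suffices to bound $\E\prod_{b\in\mathcal B}[f_b]_b$ for each nonempty $\mathcal B\subset\{1,\dots,n\}$.

Let $\mathcal K\ge0$ be a Schwartz function of integral $1$ with Fourier transform supported in $[-1,1]$. For $\vt\in\mathcal D$, set $T=T_\vt=N^{1/2-4\e}\vt^2/d$ and $\mathcal K_T=T\mathcal K(T\,\cdot)$. Define
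$$f_{b,\vt}(y)=\prod_a(1_{I_{ab}}*\mathcal K_T)(\ip{q_{ab}}y),\qquad h_{b,\vt}(y)=C\sum_a\sum_{s\in\partial I_{ab}}h\big(T(\ip{q_{ab}}y-s)\big),$$
where
$$h(x)=\frac{\sin^2(x/2)}{x^2}+\frac{\sin^2((x-1)/2)}{(x-1)^2}\asymp(1+|x|)^{-2}.$$
Then $|f_b-f_{b,\vt}|\le h_{b,\vt}$ and $\E h_{b,\vt}(g)\le C/T_\vt$. Both $f_{b,\vt}$ and $h_{b,\vt}$ are Fourier transforms of measures supported in $|x|\le dT_\vt$, with total variation $O((\log N)^d)$.

Put $Y_b=\sum_\vt\chi_{b,\vt}[f_{b,\vt}]_b$, so that $|Y_b|\le1$. By \eqref{four} and Proposition \ref{key},
$$\Big|\E\prod_{b\in\mathcal B}Y_b\Big|\le N^{-1/2+31\e}.$$
On the other hand,
$$\E\big|[f_b]_b-Y_b\big|\le\E\Big(1-\sum_\vt\chi_{b,\vt}\Big)+\sum_\vt\E\big(\chi_{b,\vt}[h_{b,\vt}]_b\big)+\sum_\vt\frac{C\,\E\chi_{b,\vt}}{T_\vt}.$$
The middle sum is at most $N^{-1/2+31\e}$, by \eqref{four} and Proposition \ref{key} with $n=1$. The other two terms are at most $N^{-1/2+11\e}$, by \eqref{mass}. All factors are bounded by $1$, so
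$$\E\prod_{b\in\mathcal B}[f_b]_b=O(N^{-1/2+31\e}).$$
Since $\e$ is arbitrary, the theorem is proved. \qed

\subsection{Proof of Corollary \ref{mom}.}
By delocalization, we may restrict all variables to $[-N^\xi,N^\xi]$ with a negligible error. On this interval, $x^p$ is an integral of indicators of intervals against a signed measure of total variation $O(N^{p\xi})$. Apply Theorem \ref{main} to each monomial of $P$ and take $\xi$ small. \qed

\subsection{Optimality of the exponent.}\label{sec:opt}
Let the variables $\sqrt Nh_{ij}$, $i\le j$, have a common law with mean $0$, variance $1$ and third moment $m_3\ne0$. A biased two-point law is an example. Take $q=N^{-1/2}(1,\dots,1)$. The expectation $\E h_{ij}h_{jk}h_{kl}$ vanishes unless $k=i$ and $l=j$, so
$$\sum_k\E\la_k^3\ip q{u_k}^2=\E\ip q{H^3q}=m_3N^{-1/2}.$$
By \eqref{rig}, replacing $\la_k$ by $\gamma_k$ costs $O(N^{-1+\e})$. Since $\sum_k\gamma_k^3=0$,
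$$\frac1N\sum_k\gamma_k^3\big(\E N\ip q{u_k}^2-1\big)=m_3N^{-1/2}+O(N^{-1+\e}).$$
Hence $|\E N\ip q{u_k}^2-1|\ge c|m_3|N^{-1/2}$ for some $k$. So the exponent $1/2$ is optimal in Corollary \ref{mom}. By the proof of that corollary, it is also optimal in Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{APSSS} M. Aizenman, R. Peled, J. Schenker, M. Shamis, S. Sodin, Matrix regularizing effects of Gaussian perturbations, \emph{Commun. Contemp. Math.} 19 (2017).
\bibitem{BBS} Z. Bao, T. Bucht, K. Schnelli, Order statistics for edge eigenvectors of Wigner matrices, arXiv:2606.17425.
\bibitem{BL22} L. Benigni, P. Lopatto, Optimal delocalization for generalized Wigner matrices, \emph{Adv. Math.} 396 (2022).
\bibitem{BL26} L. Benigni, P. Lopatto, Quantitative eigenvector universality for generalized Wigner matrices, arXiv:2606.06419.
\bibitem{BEKYY} A. Bloemendal, L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin, Isotropic local laws for sample covariance and generalized Wigner matrices, \emph{Electron. J. Probab.} 19 (2014).
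\bibitem{BHY} P. Bourgade, J. Huang, H.-T. Yau, Eigenvector statistics of sparse random matrices, \emph{Electron. J. Probab.} 22 (2017).
\bibitem{BY} P. Bourgade, H.-T. Yau, The eigenvector moment flow and local quantum unique ergodicity, \emph{Comm. Math. Phys.} 350 (2017), arXiv:1312.1301.
\bibitem{BYY} P. Bourgade, H.-T. Yau, J. Yin, Random band matrices in the delocalized phase, I, \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin, The local semicircle law for a general class of random matrices, \emph{Electron. J. Probab.} 18 (2013).
\bibitem{EPRSY} L. Erd\H os, S. P\'ech\'e, J. Ram\'irez, B. Schlein, H.-T. Yau, Bulk universality for Wigner matrices, \emph{Comm. Pure Appl. Math.} 63 (2010).
\bibitem{EX} L. Erd\H os, Y. Xu, Small deviation estimates for the largest eigenvalue of Wigner matrices, \emph{Bernoulli} 29 (2023).
\bibitem{EYYb} L. Erd\H os, H.-T. Yau, J. Yin, Universality for generalized Wigner matrices with Bernoulli distribution, \emph{J. Comb.} 2 (2011).
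\bibitem{EYYr} L. Erd\H os, H.-T. Yau, J. Yin, Rigidity of eigenvalues of generalized Wigner matrices, \emph{Adv. Math.} 229 (2012).
\bibitem{KY} A. Knowles, J. Yin, Eigenvector distribution of Wigner matrices, \emph{Probab. Theory Related Fields} 155 (2013).
\bibitem{LY} B. Landon, H.-T. Yau, Convergence of local statistics of Dyson Brownian motion, \emph{Comm. Math. Phys.} 355 (2017).
\bibitem{MY} J. Marcinek, H.-T. Yau, High dimensional normality of noisy eigenvectors, \emph{Comm. Math. Phys.} 395 (2022).
\bibitem{Osm} M. Osman, Precise delocalisation and Gumbel laws for eigenvectors of Wigner matrices, arXiv:2609.11630.
\bibitem{TV11} T. Tao, V. Vu, Random matrices: universality of local eigenvalue statistics, \emph{Acta Math.} 206 (2011).
\bibitem{TV12} T. Tao, V. Vu, Random matrices: universal properties of eigenvectors, \emph{Random Matrices Theory Appl.} 1 (2012).
\bibitem{Zha} A. Zhang, Quantitative gap universality for Wigner matrices, arXiv:2507.20442.
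\end{thebibliography}

\end{document}
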